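\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cR}{\mathcal R}
\newcommand{\frX}{\mathfrak X}\newcommand{\hh}{\mathfrak h}
\newcommand{\tX}{\widetilde X}\newcommand{\tC}{\widetilde C}
\newcommand{\tw}{\widetilde w}
\DeclareMathOperator{\HFL}{HFL}\DeclareMathOperator{\Div}{Div}
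\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}

\title{Link Floer homology and the curves on a surface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(C,o)$ be a reduced curve on a normal surface singularity $(X,o)$ whose link $M$ is a rational homology sphere, and let $L\subset M$ be the link of $C$. We prove that the link Floer homology $\HFL^-(M,L)$, in each Alexander degree, is the Borel--Moore homology of the space of effective Weil divisors on $X$ having prescribed intersection multiplicities with the branches of $C$. This holds for every analytic structure. For plane curves it is the theorem of Gorsky and N\'emethi.

The space of divisors maps to the local class group, and the fibre over the trivial class carries the first page of N\'emethi's filtered lattice homology of $(C,o)$. This gives the precise relation between that theory and Floer homology for non-planar curves: the first page is a stalk of a complex of sheaves whose cohomology computes $\HFL^-$.

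We deduce that the support of $\HFL^-(M,L)$ is always a semigroup, that the $H$--function is the Hilbert function of a general reflexive module of rank one, and that the extra grading of link lattice homology records Deligne's weights.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $(C,o)$ be a reduced complex curve singularity with branches $C_1,\dots,C_r$, $r\geq1$. For $s\in\Z^r_{\geq0}$, let $\hh(s)$ be the codimension in $\cO_{C,o}$ of the ideal of functions having order at least $s_i$ on each $C_i$. Let $\cH(s)$ be the set of functions whose orders are exactly $s_i$. For a plane curve with link $L\subset S^3$, Campillo, Delgado and Gusein-Zade \cite{CDG} recovered the Alexander polynomial of $L$ from the Euler characteristics of the projectivizations $\bP\cH(s)$. Gorsky and N\'emethi \cite{GN} lifted this to the link Floer homology of \cite{OSz}:
\begin{equation}\label{eq:GN}
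\HFL^-_{-2\hh(s)-b}(S^3,L,s)\simeq H_b(\bP\cH(s)).
\end{equation}
The right hand side makes sense in any embedding dimension. In \cite{NF} N\'emethi showed that these groups form the first pages of spectral sequences converging to the lattice homology of $(C,o)$, and he proposed them as a substitute for $\HFL^-$ when the curve is not planar.

A non-planar curve also has a Floer homology in the literal sense, as soon as it lies on a normal surface singularity $(X,o)$: it defines a link $L$ in the link $M$ of $X$. The two theories differ in general, already for a cusp on $x^2+y^3+z^7=0$, see \ref{ss:ex}. The aim of this article is to determine what $\HFL^-(M,L)$ measures in algebraic geometry, and how it is related to the theory of \cite{NF}.

\subsection{}
The answer is that functions must be replaced by Weil divisors. Assume that $M$ is a rational homology sphere, and put $H=H_1(M,\Z)$. An effective Weil divisor $D$ on $(X,o)$ has a class $h\in H$, and rational intersection multiplicities $(D\cdot C_i)$ in the sense of Mumford, whose fractional parts depend only on $h$. Let $\Div_h(s)$ be the space of such divisors with $\lfloor(D\cdot C_i)\rfloor=s_i$ for all $i$. Like $\bP\cH(s)$, it is infinite dimensional and is studied through finite jets. This gives algebraic varieties $\Div^Z_h(s)$, indexed by large exceptional cycles $Z$, and normalizing integers $d_Z$; see \ref{ss:jets}.

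Floer homology is taken over $\F=\Z/2$. We index the spin$^c$ structures by $h\in H$, and normalize the gradings as in Theorem \ref{th:BLZ}.

\begin{theorem}\label{th:A}
For every such pair $(C,o)\subset(X,o)$, every $h\in H$ and every $s\in\Z_{\geq0}^r$,
$$\HFL^-_j(M,L,h,s)\simeq H^{BM}_{2d_Z+j}\big(\Div^Z_h(s),\F\big).$$
\end{theorem}

Theorem \ref{th:main} is more precise. It holds over $\Z$ for link lattice homology, and it matches the Alexander filtration with the filtration by the conditions $(D\cdot C_i)\geq s_i$. The varieties $\Div_h^Z(s)$ can be singular and reducible, and they are built from the analytic structure. By the theorem, their Borel--Moore homology depends only on the topology.

\subsection{}{\bf The relation with the filtered lattice homology of the curve.}
The divisors of class $h$ modulo linear equivalence form an affine space $\Cl_h$, whose dimension is the geometric genus $p_g$. A point of $\Cl_h$ is a reflexive module of rank one, or a line bundle $\cL$ on a resolution. The orders of its sections along the branches define a Hilbert function $\hh_\cL$, and $\hh_{\cO}=\hh$. Write $H_h(s)$ for the $H$--function of $L$: the number $-2H_h(s)$ is the top degree of a non-torsion class in the homology of the Alexander filtration level $s$.

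\begin{theorem}\label{th:B}
(a) For each $h$ and $s$ there are constructible sheaves $\cH\cL_j$ on $\Cl_h$ and a spectral sequence
$$H^a_c(\Cl_h,\cH\cL_j)\ \Longrightarrow\ \HFL^-_{a+j}(M,L,h,s)^\vee .$$
For $h=0$, the stalk of $\cH\cL_{-2\hh(s)-b}$ at the trivial class is $H_b(\bP\cH(s),\F)$, the entry of N\'emethi's first page at the lattice point $s$ in homological degree $b$.

(b) In particular, the analogue of \eqref{eq:GN} holds, with $h=0$, for every reduced curve on a rational singularity.

(c) For every $\cL\in\Cl_h$ one has $\hh_\cL(s)-h^1(\cL)\leq H_h(s)$, with equality for general $\cL$.
\end{theorem}

\subsection{}{\bf A consequence in topology.}
The Floer homology of an algebraic link in $S^3$ is supported on the semigroup of values. In other manifolds it can be nonzero outside this semigroup, in degrees invisible to the Alexander polynomial. The additive structure nevertheless persists.

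\begin{theorem}\label{th:C}
$\HFL^-(M,L,h,s)\neq0$ if and only if $\Div_h(s)\neq\emptyset$. Hence, when the Alexander degree is written as the vector $((D\cdot C_i))_i$, the support of $\HFL^-(M,L)$ is a submonoid of $H\times\Q^r_{\geq0}$.
\end{theorem}

Proposition \ref{prop:top} reads this monoid off the resolution graph, together with the top Maslov degree and its rank at each point. Theorem \ref{th:weights} interprets the bigraded ranks of link lattice homology through mixed Hodge theory, and expresses their generating series as an integral of motivic Poincar\'e series over the class group.

\subsection{}{\bf Earlier work, and the method.}
Lattice cohomology was introduced in \cite{NL}. It was identified with Heegaard Floer homology by Zemke \cite{Ze}, and for plumbed links by Borodzik, Liu and Zemke \cite{BLZ}. The theorem of \cite{BLZ} is our only input from Floer theory. Another combinatorial filtration attached to $C\subset X$ is studied in \cite{NF2}. In the overview given in \cite{KS}, the connection between the theory for curves and the topological theory for surfaces is marked as work in progress.

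That Floer homology should be made of divisors is suggested by the work of Mrowka, Ozsv\'ath and Yu on Seifert manifolds \cite{MOY}. Our strata are variants of the spaces of effective Cartier divisors of Nagy and N\'emethi \cite{NN}. These authors proved that their spaces are smooth affine bundles over complements of subspace arrangements, and related their Euler characteristics to the topological Poincar\'e series. Proposition \ref{prop:strata} is a version of their result with contact conditions, and the case $s=0$ of Theorem \ref{th:B}(c) is also due to them. Representations of the circle attached to weighted cubes appear in the lattice spectrum of \cite{DSS}.

Knowing the strata gives only a spectral sequence. The main point is to construct a chain map. We attach to each point of weight $n$ in the cubical complex a system of $n+{\rm const}$ equations whose solutions are divisors, and we take its Euler class. The systems must vary continuously. Over a cube whose directions span a connected subgraph there is no obstruction to this, by an elementary inequality for trees. Over the other cubes we use direct sums, made strictly associative by means of partial fractions.

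\subsection{}{\bf Organization.}
Section 2 recalls link lattice homology. Section 3 introduces the varieties of divisors and describes their strata. Section 4 constructs the equations, and section 5 proves the main theorem. Section 6 contains the applications and an example.

\section{The lattice homology of a curve on a surface}

\subsection{The weights}\label{ss:weights}
Fix a resolution $\pi:\tX\to X$ with nonempty exceptional curve $E=\cup_{v\in\cV}E_v$, such that $E$ and the strict transforms $\tC_i$ form a simple normal crossing divisor. Each $E_v$ is a projective line, and $\tC_i$ meets $E$ at one point $p_i\in E_{v(i)}$. Let $\Gamma$ be the dual graph of this divisor. It is a tree with vertex set $\cW=\cV\sqcup\{1,\dots,r\}$. We call the last $r$ vertices {\it arrows}.

Let $\Lambda=\oplus_v\Z E_v$, with its negative definite intersection form. Let $\Lambda'$ be the dual lattice and $K\in\Lambda'$ the canonical cycle. Then $H=\Lambda'/\Lambda$. Fix $h\in H$, and let $r_h\in\Lambda'$ be its representative with coefficients in $[0,1)$. For $\lambda=(l,s)\in\Lambda\times\Z^r=\Z^{\cW}$ put
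\begin{equation}\label{eq:w}
\chi_h(l)=-\tfrac12(l,l+K+2r_h),\qquad
w(\lambda)=\chi_h(l)+\sum_i\max\{0,s_i-l_{v(i)}\}.
\end{equation}
We write $E_u$, $u\in\cW$, for the basis of $\Z^\cW$, and $E_I=\sum_{u\in I}E_u$. For $v\in\cV$,
\begin{equation}\label{eq:k}
k_v(\lambda):=w(\lambda+E_v)-w(\lambda)=1-(r_h+l,E_v)-\#\{i:v(i)=v,\ s_i>l_v\}.
\end{equation}

The cube $\square=(\lambda,I)$ has vertices $\lambda+E_J$, $J\subset I$. Its top vertex is denoted by $\lambda^+=\lambda+E_I$. Let $S_n\subset\R^\cW$ be the union of the cubes all of whose vertices have weight at most $n$. For subcomplexes $\Sigma'\subset\Sigma$ set
$$\bH_j(\Sigma,\Sigma')=\bigoplus_{b-2n=j}H_b(S_n\cap\Sigma,S_n\cap\Sigma').$$
The operator $U$ is induced by $S_n\subset S_{n+1}$. Coefficients are in $\Z$ or in a field. Finally, put
$$\frX_s=\R^\cV\times\{y\in\R^r:y\geq s\},\qquad \frX_s^+=\cup_{i=1}^r\frX_{s+E_i}.$$
Since $w$ is nondecreasing in $s$, the space $\frX_s$ deformation retracts onto the slice $\R^\cV\times\{s\}$ compatibly with all the $S_n$.

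\subsection{The connection with link Floer homology}

\begin{theorem}[{\cite[Theorem 1.1]{BLZ}}]\label{th:BLZ}
Index the spin$^c$ structures of $M$ suitably by $H$, reverse the sign of the Alexander grading, and translate the Alexander and Maslov gradings by suitable constants depending on $h$. Then, over $\F$, the homology of the level $s$ of the Alexander filtration is $\bH_*(\frX_s)$, and
$$\HFL^-_j(M,L,h,s)\simeq\bH_j(\frX_s,\frX_s^+).$$
\end{theorem}

Let us explain the translation. The cited theorem gives a graded $A_\infty$ equivalence between the link lattice complex and the full link Floer complex, over the completed ring with two variables $\mathcal U_i,\mathcal V_i$ for each component. The link lattice complex is generated by the cubes of the graph $\Gamma$ which contain all arrow directions. On such a cube the quadratic weight is $\chi_h(l)+\sum_i\epsilon_i(s_i-l_{v(i)})$, where $\epsilon\in\{0,1\}^r$ and $s$ records the Alexander degree. Its maximum over $\epsilon$ is $w(l,s)$. Thus the part of degree $s$ is the complex of the slice $\R^\cV\times\{s\}$, and $\mathcal V_i$ acts as the inclusion $\frX_{s+E_i}\subset\frX_s$. The group $\HFL^-$ is the Koszul homology of the $\mathcal V_i$, and in degree $s$ the Koszul complex is the cubical complex of $(\frX_s,\frX_s^+)$.

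\subsection{Reduction to a rectangle}
A cycle $Z=\sum z_vE_v\geq E$ is called {\it large} if $-(Z,E_v)$ and $-(Z+r_h,E_v)$ are both at least $(K,E_v)$ for all $v$. There are large cycles with arbitrarily big coefficients. Fix one, and put
$$R=\prod_v[0,z_v]\times\prod_i[0,z_{v(i)}]\subset\R^\cW .$$

\begin{lemma}\label{lem:box}
If $0\leq s_i\leq z_{v(i)}$ for all $i$, then $\bH_*(\frX_s\cap R)\to\bH_*(\frX_s)$ is an isomorphism.
\end{lemma}

\begin{proof}
We work in the slice, where each $S_n$ lies in a rectangle $[a,a']$ with $a\leq0$ and $a'\geq Z$. If $a'\neq Z$, choose $v$ in the support of $a'-Z$ with $(a'-Z,E_v)<0$. For $l\leq a'$ with $l_v=a'_v$, formula \eqref{eq:k} gives $k_v(l-E_v,s)\geq2+(K,E_v)+E_v^2=0$. So we may push this face down, replacing $a'$ by $a'-E_v$.

If $a\neq0$, the negative part of $a+r_h$ has the same support as $a$. Intersecting with it, we find $v$ in this support with $(a+r_h,E_v)\geq1$. Then $k_v(l,s)\leq0$ for $l\geq a$ with $l_v=a_v$, and we may replace $a$ by $a+E_v$.
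\end{proof}

The second step is valid for every $s\in\Z^r$. It shows that $\bH_*(\frX_s,\frX_s^+)=0$ unless $s\geq0$.

\section{The varieties of divisors}

\subsection{Divisors as sections}
The Mumford pullback of an effective Weil divisor $D$ is $\pi^*D=\widetilde D+l'$, where $l'\in\Lambda'$ is determined by the equations $(\pi^*D,E_v)=0$. One has $l'\geq0$. The class of $D$ is $[l']\in H$. If it equals $h$, then $l'=r_h+l(D)$ with $l(D)\in\Lambda_{\geq0}$.

Let $\Cl_h$ be the space of line bundles on $\tX$ with Chern class $-r_h$. It is a torsor under $H^1(\cO_{\tX})\simeq\C^{p_g}$. The divisor $\widetilde D+l(D)$ is cut out by a section $f$ of some $\cL\in\Cl_h$. In this way the effective divisors of class $h$ correspond to the pairs $(\cL,f)$, with $f\neq0$ taken up to a unit. Moreover, $\lfloor(D\cdot C_i)\rfloor$ is the order of $f|_{\tC_i}$. We denote by $\hh_\cL(s)$ the codimension in $H^0(\tX,\cL)$ of the sections for which these orders are at least $s_i$.

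\subsection{Finite jets}\label{ss:jets}
By the vanishing theorem of Grauert--Riemenschneider and Laufer, a line bundle of degree at least $(K,E_v)$ on each $E_v$ has no $H^1$; see \cite{NB}. Since $Z$ is large, $H^1(\cO_{\tX})=H^1(\cO_Z)$, and for $\cL\in\Cl_h$ the space
$$H^0(Z,\cL)=H^0(\tX,\cL)/H^0(\tX,\cL(-Z))$$
has dimension $\chi_h(Z)+h^1(\cL)$. For an affine variety $V$, the logarithm classifies the line bundles on $V\times Z$ that are trivial on $V\times E$ by $\cO(V)\otimes H^1(\cO_Z)$. In particular, $\Cl_h\times Z$ carries a universal line bundle. Hence we have an algebraic variety
$$\cD=\{(\cL,f):\cL\in\Cl_h,\ f\in H^0(Z,\cL)\},$$
on which $\T=\C^*$ acts by scaling $f$. For $0\leq s_i\leq z_{v(i)}$, let $\cD(s)\subset\cD$ be the closed subvariety where $f|_{\tC_i}$ has order at least $s_i$ for all $i$. Whenever we speak of $\Div_h^Z(s)$ we assume $s_i<z_{v(i)}$, and we set
$$\Div^Z_h(s)=\big(\cD(s)\setminus\cup_i\cD(s+E_i)\big)/\T,\qquad d_Z=p_g+\chi_h(Z)-1 .$$
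As in the definition of $\bP\cH(s)$, we divide by the constants and not by the contractible group of units with value $1$.

\subsection{A linear model}\label{ss:model}
Fix $\cL_0\in\Cl_h$ and an integer $m\gg0$. On each $E_v$ choose $m$ distinct points $q$, away from the nodes and the $p_i$. At each of them choose coordinates $(x,y)$ with $E_v=\{x=0\}$. Put
$$B_v=\bigoplus_{q\in E_v}\C[x]/(x^{z_v}),\qquad B=\bigoplus_vB_v,\qquad P=xB,\qquad\beta=\dim B.$$
A point $\phi=(\phi_q)\in P$ defines the Cartier divisor $N_\phi=\sum_q\{y=\phi_q(x)\}$ on $Z$. Put
$$\cM=\cL_0|_Z(N_0),\qquad \cL_\phi=\cM(-N_\phi),\qquad A=H^0(Z,\cM).$$
Trivialize $\cM$ near each $q$ and define
$$\Delta_\phi:A\to B,\qquad \Delta_\phi f=\big(f(x,\phi_q(x))\big)_q,\qquad \Delta=\Delta_0.$$
Then $\ker\Delta_\phi=H^0(Z,\cL_\phi)$.

For a lattice point $\lambda=(l,s)$ of $R$, let $\cI_\lambda\subset\cO_Z$ be the ideal of functions which vanish on the cycle $l$ and whose restriction to $\tC_i$ has order at least $s_i$. For $m\gg0$ all the sheaves $\cI_\lambda\cM$ are globally generated and have no $H^1$. Set
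$$A(\lambda)=H^0(\cI_\lambda\cM),\qquad B(\lambda)=\oplus_v\,x^{l_v}B_v .$$
Then $A(\lambda)\cap A(\lambda')=A(\max\{\lambda,\lambda'\})$. By Riemann--Roch,
\begin{equation}\label{eq:tw}
\tw(\lambda):=\dim A/A(\lambda)+\dim B(\lambda)=w(\lambda)+\beta .
\end{equation}
We use the following two properties, for cubes contained in $R$.
\begin{itemize}
\item[(P1)] $\Delta_\phi A(\lambda)\subset B(\lambda)$. For a cube $(\lambda,I)$ and $f\in A(\lambda)$ one has $\Delta_\phi f\equiv\Delta f$ modulo $B(\lambda^+)$.
\item[(P2)] For $v\in\cV$, the map $A(\lambda)/A(\lambda+E_v)\to B(\lambda)/B(\lambda+E_v)$ induced by $\Delta$ is the evaluation of $H^0(\bP^1,\cO(m+k_v(\lambda)-1))$ at $m$ distinct points. It is onto if $k_v(\lambda)\geq0$, and injective if $k_v(\lambda)\leq0$.
\end{itemize}
Let $Y=P\times A$, with $\T$ scaling $A$, and let
$$\cZ(\lambda)=\{(\phi,f)\in Y:f\in A(\lambda),\ \Delta_\phi f=0\}.$$

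\begin{lemma}\label{lem:model}
There are equivariant isomorphisms $\cZ(0,s)\simeq\cD(s)\times\C^{\dim P-p_g}$, compatible with the inclusions as $s$ varies.
\end{lemma}

\begin{proof}
The variety $\cZ(0,s)$ is the pullback of $\cD(s)$ by the map $P\to\Cl_h$, $\phi\mapsto\cL_\phi$. Up to sign, this map is given by the principal parts $\log(1-\phi_q/y)$. Choose a chain $E=Z_0<Z_1<\dots<Z$ with $Z_{j+1}=Z_j+E_{v_j}$. At step $j$ there appear $m$ new coefficients of $\phi$. They act by translation on the fibres of $H^1(\cO_{Z_{j+1}})\to H^1(\cO_{Z_j})$, through the map $\C^m\to H^1(E_{v_j},\cO(-Z_j))$ given by simple poles at the points $q$. This map is onto for $m\gg0$. So a triangular change of coordinates turns $P\to\Cl_h$ into a projection.
\end{proof}

\subsection{An adapted basis}
A {\it site} is an element of $\cV$ or an edge of $\Gamma$. For $u\in\cW$, let $\st(u)$ consist of the edges at $u$, together with $u$ itself if $u\in\cV$. Put $B_c=0$ if $c$ is an edge.

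\begin{lemma}\label{lem:basis}
There is a decomposition $A=\oplus_cA_c$, indexed by the sites, such that $A(\lambda)=\oplus_cA_c(\lambda)$, where $A_c(\lambda)=A_c\cap A(\lambda)$. If $c\notin\st(u)$, then $A_c(\lambda)$ does not depend on $\lambda_u$. If moreover $u\in\cV$, then $\Delta A_c$ has zero component in $B_u$.
\end{lemma}

\begin{proof}
Below, every coordinate of $\lambda$ which is not mentioned takes its maximal value in $R$.

For an edge $uv$ with $u,v\in\cV$, let $x,y$ be local equations of $E_u,E_v$ at the node. For each $a<z_u$ and $a'<z_v$ choose a section in $A(\lambda)$, where $l_u=a$ and $l_v=a'$, whose germ is $x^ay^{a'}$ times a unit. For the edge joining $v$ to an arrow $i$, and for each $a<z_v$, choose a section in $A(\lambda)$, where $l_v=a$ and $s_i=0$, of order exactly $a$ on $\tC_i$. These sections span the spaces $A_c$ of the edges. Let $A_v$ be the space $A(\lambda)$ with $l_v=0$.

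Consider the map taking jets modulo $(x^{z_u},y^{z_v})$ at the nodes, and restricting to the schemes $\tC_i\cap Z$. It sends the chosen sections to a basis, by triangularity, and its kernel is $\oplus_vA_v$. For any $\lambda$ and $f\in A(\lambda)$, the jets of $f$ are a combination of the jets of those chosen sections which lie in $A(\lambda)$. After subtracting this combination we are left with a sum of elements $f_v\in A_v$. Each $f_v$ lies in $A(\lambda)$, because the other summands vanish on $z_vE_v$. This gives the decomposition of $A(\lambda)$. The other assertions hold since the elements of $A_c$ have the maximal order in each direction $u$ with $c\notin\st(u)$.
\end{proof}

\subsection{The strata}\label{ss:strata}
Fix $\lambda=(l,s)$ in $R$. Let $I=\{v\in\cV:l_v<z_v\}$ and $\lambda^+=\lambda+E_I$. For $J\subset I$ put
$$T_J=\ker\big(\Delta:A(\lambda+E_J)/A(\lambda^+)\to B/B(\lambda^+)\big),$$
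and set
$$T^\circ=T_\emptyset\setminus\cup_{v\in I}T_{\{v\}},\qquad \cZ^\circ(\lambda)=\cZ(\lambda)\setminus\cup_{v\in I}\cZ(\lambda+E_v).$$
For fixed $s$, the sets $\cZ^\circ(l,s)$ form a partition of $\cZ(0,s)$. Write $\bar f$ for the class of $f$ modulo $A(\lambda^+)$.

\begin{proposition}\label{prop:strata}
For $m\gg0$ the map
$$P\times\{f\in A(\lambda):\bar f\in T^\circ\}\to B(\lambda^+),\qquad(\phi,f)\mapsto\Delta_\phi f,$$
is a submersion. Its zero set $\cZ^\circ(\lambda)$ is an iterated affine bundle over $T^\circ$. If it is nonempty, it is smooth and irreducible, of codimension $\tw(\lambda)$ in $Y$.
\end{proposition}

\begin{proof}
Choose a chain from $\lambda^0=\lambda^+$ to $(Z,s)$ with steps $\lambda^{j+1}=\lambda^j+E_{v_j}$, and split the corresponding filtration of $A(\lambda)$. Consider step $j$. Write $v=v_j$ and $a=\lambda^j_v-l_v\geq1$. The step has $m$ equations, the coefficients of $x^{l_v+a}$ in $\Delta_\phi f$ at the points $q\in E_v$. Its unknowns are the component $f^j\in A(\lambda^j)/A(\lambda^{j+1})$ of $f$ and the coefficients $\phi_{q,a}$ of $x^a$ in the $\phi_q$. Near $q$ write $f=x^{l_v}(f_0(y)+xf_1(y)+\cdots)$. The equation at $q$ is
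$$f^j(q)+f_0'(q)\,\phi_{q,a}+(\text{terms in $\bar f$ and earlier unknowns}).$$
Here $f_0$ is a nonzero section of $\cM(-l)|_{E_v}$, determined by $\bar f$. It has degree $m-(r_h+l,E_v)$ and vanishes at all $m$ points $q$. So $f'_0(q)=0$ for at most $-(r_h+l,E_v)$ of them. This bound does not depend on $m$. By (P2), for $m\gg0$ the values of $f^j$ at these points can be prescribed. Thus the system is triangular, and each step is affine linear and surjective in its own unknowns. This proves the first two claims.

If $T^\circ\neq\emptyset$, its points are sections of a line bundle on the curve $E_I$ which vanish on no component. This curve is a forest of projective lines, so the bundle has no $H^1$. Equivalently, $A(\lambda)\to B(\lambda)/B(\lambda^+)$ is onto. The codimension now follows from \eqref{eq:tw}.
\end{proof}

\section{Systems of equations over the cubes}

\subsection{Admissible subspaces}
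Put $G=A\oplus B$. A cube $\square=(\lambda,I)\subset R$ defines a flag $G^0\subset G^1\subset G^2\subset G^3\subset G$ by
$$G^0=A(\lambda^+),\qquad G^2=\{(f,g):f\in A(\lambda),\ g-\Delta f\in B(\lambda^+)\},$$
$$G^1=G^2\cap A,\qquad G^3=A(\lambda)\oplus B .$$
A subspace $N\subset G$ is {\it admissible} for $\square$ if
$$G^0\subset N\subset G^3\qquad\text{and}\qquad N\cap G^2\subset G^1.$$
A linear map on $G$ is admissible if its kernel is. By (P1), for admissible $N$,
\begin{equation}\label{eq:adm}
(f,g)\in N,\ \ g\equiv\Delta_\phi f \bmod B(\lambda^+)\quad\Longrightarrow\quad f\in A(\lambda),\ \ g=0 .
\end{equation}

A subspace which is admissible for a face $(\mu,J)$ of $\square$ is admissible for $\square$. Indeed, $\lambda\leq\mu\leq\mu^+\leq\lambda^+$, which gives the first condition. If $(f,g)\in N\cap G^2$, then $f\in A(\mu)$ and $g-\Delta f\in B(\mu^+)$, so $g=0$.

For $x\in R$, let $\tw(x)$ be the maximum of $\tw$ over the vertices of the smallest cube containing $x$. We regard $\C^k$ as the first $k$ coordinates in $\C^{\max\tw}$. The rest of this section proves the following statement.

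\begin{proposition}\label{prop:eq}
There is a continuous family of linear maps $\sigma_x:G\to\C^{\max\tw}$, $x\in R$, such that $\sigma_x$ takes values in $\C^{\tw(x)}$ and is admissible for each cube containing $x$.
\end{proposition}

\subsection{Blocks}
The {\it blocks} of $\square=(\lambda,I)$ are the sets $\Omega=\cup_{u\in I'}\st(u)$, where $I'$ is a connected component of $I$ in $\Gamma$, and each of the remaining sites taken alone. For the latter we put $I'=\emptyset$. The blocks partition the sites, and the partition of a face is finer. A subscript $\Omega$ denotes the sum over the sites in $\Omega$. Formula \eqref{eq:tw} gives $\tw=\sum_\Omega\tw_\Omega$, and on $\square$ the summand $\tw_\Omega$ depends only on the directions in $I'$.

Each $G^a$ is the direct sum of its intersections with the spaces $G_\Omega$. To see this it suffices to check that $\Delta A_\Omega(\lambda)\subset B_\Omega+B(\lambda^+)$. By Lemma \ref{lem:basis}, a component in $B_v$ with $v\notin\Omega$ can occur only if $\st(v)$ meets $\Omega$. Then $v\notin I$, so $B_v(\lambda)=B_v(\lambda^+)$. Consequently admissibility makes sense in each $G_\Omega$, and a sum $\oplus N_\Omega$ is admissible exactly when each summand is.

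Let $\Delta_\square:A(\lambda)/A(\lambda^+)\to B(\lambda)/B(\lambda^+)$ be induced by $\Delta$. Put
\begin{equation}\label{eq:nu}
\begin{split}
\nu(\square)&=\dim G/G^3+\dim G^2/G^1\\
&=\tw(\lambda)-\dim\coker\Delta_\square=\tw(\lambda^+)-\dim\ker\Delta_\square,
\end{split}
\end{equation}
and define $\nu_\Omega(\square)$ in the same way in each block. Maxima and minima over a cube are taken over its vertices.

\begin{lemma}\label{lem:num}
(a) $\nu_\Omega(\square)\leq\min_\square\tw_\Omega$.

(b) Suppose that $I$ is connected and that $s_i\geq l_{v(i)}$ for each arrow $i\in I$. Then $2(\max_\square w-\min_\square w)\geq|I|-1$.

(c) If $I\subset\cV$, then $\nu(\square)=\min_\square\tw$, and each $S_n\cap\square$ is empty or contractible.
\end{lemma}

\begin{proof}
(a) For a vertex $\mu$ of $\square$, the cokernel of $\Delta_\square$ in the block $\Omega$ surjects onto the cokernel of $A_\Omega(\lambda)/A_\Omega(\mu)\to B_\Omega(\lambda)/B_\Omega(\mu)$. The latter has dimension at least $\tw_\Omega(\lambda)-\tw_\Omega(\mu)$.

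(b) An arrow with $s_i>l_{v(i)}$ raises $w$ by one along every edge in its direction. Removing it lowers $\max w-\min w$ by one, so we may assume that there are no such arrows. Then $w(\lambda+E_J)$ is an affine function of $E_J$, minus the number of edges of $\Gamma$ inside $J$. Let $I=J\sqcup J'$ be a two-colouring of the tree $I$. Then
$$w(\lambda+E_J)+w(\lambda+E_{J'})-w(\lambda)-w(\lambda^+)$$
is the number of edges of $I$, which is at least $|I|-1$.

(c) We use induction on $|I|$; the case $I=\emptyset$ is clear. Take $v\in I$ with at most one neighbour in $I$. By \eqref{eq:k}, the increments $k_v$ along the edges of $\square$ take at most two consecutive values. So they are all $\geq0$ or all $\leq0$.

In the first case every $S_n\cap\square$ retracts onto its part in the face $(\lambda,I\setminus v)$. By (P2), applied to the edge ending at $\lambda^+$, the maps $\Delta_\square$ of the cube and of this face have the same cokernel. In the second case we retract onto $(\lambda+E_v,I\setminus v)$. By (P2), applied to the edge starting at $\lambda$, the two maps have the same kernel. In both cases $\nu$ and $\min\tw$ are unchanged.
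\end{proof}

\subsection{Equations with values in rational functions}
Join each $v\in\cV$ to the edges in $\st(v)$. This makes the set of sites into a tree, which we embed piecewise linearly in $\C^*$. A block $\Omega$ spans a subtree $|\Omega|$. Different blocks of one cube span disjoint subtrees.

Let $\Omega$ be a block of $\square$ and $k=\max_\square\tw_\Omega$. Define $\cR_\Omega(\square)$ as the set of pairs $(Q,\tau)$ with the following properties.
\begin{itemize}
\item $Q\in\C[t]$ has degree at most $k$, and $Q(0)=1$.
\item $\tau:G_\Omega\to\C(t)$ is an admissible linear map. Its values vanish at $\infty$, have all their poles in $|\Omega|$, and become polynomials after multiplication by $Q$.
\end{itemize}
The topology is given by the coefficients of $Q$ and $Q\tau$.

Let $\square'$ be a face of $\square$, and let $\Omega$ be the union of the blocks $\Omega_a$ of $\square'$. There is a continuous {\it sum}
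\begin{equation}\label{eq:sum}
\prod_a\cR_{\Omega_a}(\square')\to\cR_\Omega(\square),\qquad (Q_a,\tau_a)_a\mapsto\Big(\prod Q_a,\sum\tau_a\Big).
\end{equation}
Indeed, the poles of different $\tau_a$ are disjoint, so the kernel of $\sum\tau_a$ is $\oplus\ker\tau_a$. This is admissible for $\square'$, hence for $\square$. The degree of $\prod Q_a$ is at most $\max_{\square'}\tw_\Omega\leq k$. The sum is strictly associative and commutative.

\begin{lemma}\label{lem:conn}
$\cR_\Omega(\square)$ is nonempty and $2(\max_\square\tw_\Omega-\min_\square\tw_\Omega)$--connected.
\end{lemma}

\begin{proof}
View $Q$ as a divisor of degree $k$ on $\bP^1\setminus\{0\}$, with multiplicity $k-\deg Q$ at $\infty$. Move its points by a strong deformation retraction of $\bP^1\setminus\{0\}$ onto $|\Omega|$, and keep $\tau$ fixed. The points lying in $|\Omega|$ do not move, so $Q\tau$ remains a polynomial of degree less than $k$. It varies continuously, since it is determined by $Q$ and the first $k$ Taylor coefficients of $\tau$ at $0$. At the end all roots lie in $|\Omega|$, and $Q\tau$ can be any admissible map to the polynomials of degree less than $k$. As ${\rm Sym}^k|\Omega|$ is contractible, $\cR_\Omega(\square)$ is homotopy equivalent to the space of admissible maps $G_\Omega\to\C^k$.

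Write $G_\Omega=G^1_\Omega\oplus V_1\oplus V_2\oplus V_3$, with $G^2_\Omega=G^1_\Omega\oplus V_1$ and $G^3_\Omega=G^2_\Omega\oplus V_2$. An admissible map is injective on $V_1\oplus V_3$. Scale it to zero on $G^1_\Omega\oplus V_2$. For a nonzero factor this is composition with an automorphism preserving the flag. For the factor zero the kernel is $G^1_\Omega\oplus V_2$. So the map stays admissible throughout. We have retracted onto the space of injective maps $\C^{\nu_\Omega}\to\C^k$, which is $2(k-\nu_\Omega)$--connected. Now apply Lemma \ref{lem:num}(a).
\end{proof}

\subsection{Proof of Proposition \ref{prop:eq}}
The {\it type} of a block consists of $\Omega$, its set of directions $I'$, and the subspaces $A_\Omega(\lambda+E_J)$ and $B_\Omega(\lambda+E_J)$ for $J\subset I'$. The type determines $\cR_\Omega(\square)$, and also the types of the blocks into which $\Omega$ splits on the faces of $[0,1]^{I'}$. It does not change when we pass to a face of $\square$ in a direction outside $I'$. Call an arrow $i\in I'$ {\it idle} if these subspaces do not depend on whether $i\in J$. This happens whenever $s_i<l_{v(i)}$.

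By induction on $|I'|$ we choose, for each type, a continuous map $[0,1]^{I'}\to\cR_\Omega(\square)$ such that
\begin{itemize}
\item[(i)] on each proper face it is the sum \eqref{eq:sum} of the maps already chosen;
\item[(ii)] it does not depend on the idle coordinates.
\end{itemize}
For $I'=\emptyset$ take any point. In general, (i) prescribes a map on the boundary sphere $S^{|I'|-1}$. It is well defined by induction and by the associativity of the sum.

Suppose that $i$ is idle. The two faces perpendicular to this direction have the single block $\Omega$, with the same type. On the other faces $i$ is still idle. So the boundary map extends constantly in the direction $i$, and (ii) holds. If no arrow is idle, Lemmas \ref{lem:num}(b) and \ref{lem:conn} show that $\cR_\Omega(\square)$ is $(|I'|-1)$--connected. So the boundary map extends in this case too.

On an arbitrary cube take the sum over its blocks. By (i), these sums glue to a continuous family $(Q_x,\tau_x)$, $x\in R$. Here $\deg Q_x\leq\tw(x)$, and $\tau_x:G\to\C(t)$ is admissible for the cubes containing $x$. Write $\tau_x=\sum_{j\geq1}\tau_{x,j}t^{j-1}$. Since $Q_x\tau_x$ has degree less than $\tw(x)$, the first $\tw(x)$ coefficients $\tau_{x,j}$ have the same common kernel as $\tau_x$. Choose a continuous function $\rho_j$ on $R$ which is nonzero exactly on the open set $\{\tw\geq j\}$. Then $\sigma_x=(\rho_j(x)\tau_{x,j})_j$ has the required properties. \qed

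\section{The comparison with the varieties of divisors}

\subsection{The chain map}
For a subcomplex $\Sigma\subset R$, let $\cZ_\Sigma$ be the union of the $\cZ(\lambda)$ over the lattice points of $\Sigma$. Define
$$\sigma:R\times Y\to\C^{\max\tw},\qquad\sigma(x,\phi,f)=\sigma_x(f,\Delta_\phi f).$$
This map is $\T$--equivariant, and it sends $(S_n\cap R)\times Y$ into $\C^{n+\beta}$. By \eqref{eq:adm}, it has no zeros on $\Sigma\times(Y\setminus\cZ_\Sigma)$.

We compute equivariant cohomology with singular cochains on the Borel construction, and we write $U$ for the Euler class of $\C$. Let $\theta_k$ be a cocycle representing the equivariant Thom class of $(\C^k,\C^k\setminus0)$. To a singular $b$--chain $c$ of $S_n\cap R$ we assign the slant product
$$\Phi(c)=\sigma^*\theta_{n+\beta}/c\in C_\T^{2n+2\beta-b}(Y).$$
With the usual signs this is a chain map. If $c$ lies in $\Sigma$, then $\Phi(c)$ vanishes on $Y\setminus\cZ_\Sigma$. We obtain morphisms
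$$\Phi:\bH_j(\Sigma,\Sigma')\to H_\T^{2\beta-j}(Y\setminus\cZ_{\Sigma'},\,Y\setminus\cZ_\Sigma),$$
compatible with inclusions and with long exact sequences. They commute with $U$, because the restriction of $\theta_{k+1}$ to $(\C^k,\C^k\setminus0)$ represents $U\theta_k$.

\subsection{A single cube}\label{ss:cube}
We use the notation of \ref{ss:strata}. Let $\square=(\lambda,I)$. For $J\subset I$ let $\square_J=(\lambda+E_J,I\setminus J)$, and put $\square^+=\cup_{v\in I}\square_{\{v\}}$ and $T^+=\cup_{v\in I}T_{\{v\}}$.

\begin{proposition}\label{prop:cube}
$\Phi$ is an isomorphism for the pair $(\square,\square^+)$.
\end{proposition}

\begin{proof}
Choose a linear projection $\pr:B\to B(\lambda^+)$. Put $W=A/A(\lambda^+)\oplus B(\lambda^+)$ and
$$\kappa:Y\to P\times W,\qquad\kappa(\phi,f)=(\phi,\bar f,\pr\Delta_\phi f).$$
We regard the $T_J$ as subspaces of the first summand of $W$. Then $\kappa^{-1}(P\times T_J)=\cZ(\lambda+E_J)$. For $x\in\square$ the expression
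$$\sigma'(x,\phi,\bar f,g)=\sigma_x\big(f,(1-\pr)\Delta_\phi f+g\big)$$
is well defined, since $\sigma_x$ and $(1-\pr)\Delta_\phi$ vanish on $A(\lambda^+)$. Its pullback by $\kappa$ is $\sigma$. If $x\in\square_J$, then by \eqref{eq:adm} its zeros lie in $P\times T_J$. Hence $\Phi=\kappa^*\Phi'$, where $\Phi'$ is constructed from $\sigma'$. We drop the contractible factor $P$ from the target of $\kappa$.

Consider first $\Phi':\bH_*(\square_J)\to H^*_\T(W,W\setminus T_J)$. By \eqref{eq:nu}, $T_J$ has codimension $\nu=\nu(\square_J)$ in $W$. So the target maps isomorphically onto the ideal $(U^\nu)$ of $H^*_\T(W)$. By Lemma \ref{lem:num}(c), the source has one generator, the class of a point, for each $n$ with $n+\beta\geq\nu$. Its image in $H^*_\T(W)$ is the Euler class $U^{n+\beta}$. Thus $\Phi'$ is an isomorphism for each $\square_J$. Since $\square_J\cap\square_{J'}=\square_{J\cup J'}$ and $T_J\cap T_{J'}=T_{J\cup J'}$, the Mayer--Vietoris sequences and the five lemma give
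$$\Phi':\bH_*(\square,\square^+)\simeq H^*_\T(W\setminus T^+,W\setminus T_\emptyset).$$

By Proposition \ref{prop:strata}, the map $\kappa:Y\to W$ is transversal to $T^\circ$, and $\cZ^\circ(\lambda)=\kappa^{-1}(T^\circ)\to T^\circ$ is a homotopy equivalence. Being equivariant, it induces an isomorphism in equivariant cohomology. By the Thom isomorphism, $\kappa^*$ is an isomorphism as well.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
With coefficients in $\Z$ or in any field, there are isomorphisms
$$\bH_j(\frX_s)\simeq H^{BM,\T}_{2d_Z+2+j}(\cD(s))\qquad(0\leq s_i\leq z_{v(i)}),$$
which commute with $U$ and with the maps induced by the inclusions as $s$ varies. If $s_i<z_{v(i)}$ for all $i$, then
$$\bH_j(\frX_s,\frX^+_s)\simeq H^{BM}_{2d_Z+j}(\Div^Z_h(s)).$$
\end{theorem}

Here equivariant Borel--Moore homology is graded so that the fundamental class of a variety $V$ has degree $2\dim V$.

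\begin{proof}
Fix $s$, and list the lattice points $l$ of $[0,Z]$ in order of decreasing $|l|=\sum l_v$. Build the slice $[0,Z]\times\{s\}$ by adding the cubes $\square$ of \ref{ss:cube} in this order. Each new cube meets the previous ones in $\square^+$, and $\cZ_\Sigma$ grows by the stratum $\cZ^\circ(l,s)$. By excision, Proposition \ref{prop:cube} and the five lemma, $\Phi$ is an isomorphism for the slice.

The complex $\frX_s\cap R$ retracts onto this slice, and both have $\cZ_\Sigma=\cZ(0,s)$. So $\Phi$ is an isomorphism for $\frX_s\cap R$. On both sides, intersection corresponds to the maximum of the vectors $s$. By Mayer--Vietoris, $\Phi$ is therefore an isomorphism for unions of such complexes, and for pairs of unions. By Lemma \ref{lem:box} and the same argument, we may omit the intersection with $R$.

It remains to apply Poincar\'e duality on $Y$ and Lemma \ref{lem:model}, noting that $\dim Y=\dim P+\chi_h(Z)+\beta$. For the second isomorphism, $\T$ acts freely outside $\cup_i\cZ(0,s+E_i)$, and we apply duality on the quotient.
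\end{proof}

Theorem \ref{th:A} follows from Theorems \ref{th:BLZ} and \ref{th:main}.

\section{Applications}

\subsection{The class group; proof of Theorem \ref{th:B}}
Let $\varpi:\Div^Z_h(s)\to\Cl_h$ be the projection, and put $\cH\cL_j=R^{2d_Z+j}\varpi_!\F$. Its Leray spectral sequence converges to $H^*_c(\Div^Z_h(s),\F)$, which is dual to $\HFL^-$ by Theorem \ref{th:A}.

Let $h=0$. The space $H^0(\cO_Z)$ has dimension $d_Z+1$. It surjects onto the quotient of $\cO_{C,o}$ by the functions of order greater than $s_i$ on every $C_i$. So the fibre of $\varpi$ over the trivial class is homotopy equivalent to $\bP\cH(s)$, and if nonempty it is smooth of dimension $d_Z-\hh(s)$. Poincar\'e duality gives the stalks stated in (a). They are the entries of the first page by \cite[\S4.7 and \S6.1]{NF}. For a rational singularity $\Cl_0$ is a point, which gives (b).

For (c), Theorem \ref{th:BLZ} and Lemma \ref{lem:box} give $H_h(s)=\min_{0\leq l\leq Z}w(l,s)$. The fibre of $\cZ(0,s)$ over $\phi$ is a subspace of $A$ of codimension $\beta-h^1(\cL_\phi)+\hh_{\cL_\phi}(s)$. It contains the fibre of each $\cZ(l,s)$, which is given by $\beta+w(l,s)$ linear equations. This is the inequality. By Proposition \ref{prop:strata}, $\cZ(0,s)$ has codimension at least $\beta+H_h(s)$ in $Y$. The same bound then holds for its general fibre, which gives the equality. \qed

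\subsection{The support; proof of Theorem \ref{th:C}}
A nonempty variety has nonzero top Borel--Moore homology, whose rank is the number of its components of maximal dimension. Every jet in $\Div^Z_h(s)$ lifts to a divisor. So the first assertion follows from Theorem \ref{th:A}. The second holds because classes and intersection multiplicities are additive under the sum of divisors. \qed

\begin{proposition}\label{prop:top}
Let $\Lambda(h,s)$ be the set of $l\in\Lambda_{\geq0}$ such that $l_{v(i)}\leq s_i$ for all $i$, and $k_v(l,s)\geq1$ for all $v$. Then $\HFL^-(M,L,h,s)\neq0$ if and only if $\Lambda(h,s)\neq\emptyset$. In this case its top degree is $-2\min_{l\in\Lambda(h,s)}w(l,s)$, and its rank in that degree is the number of points attaining the minimum.
\end{proposition}

\begin{proof}
We claim that $\Lambda(h,s)=\{l(D):D\in\Div_h(s)\}$. If $l=l(D)$, then $\widetilde D$ meets $E_v$ with total multiplicity $-(r_h+l,E_v)$, and it meets $\tC_i$ with multiplicity $s_i-l_{v(i)}$. In particular it passes through $p_i$ when $s_i>l_{v(i)}$. By \eqref{eq:k}, $l\in\Lambda(h,s)$. Conversely, given such an $l$, take for $\widetilde D$ a union of $-(r_h+l,E_v)$ discs transversal to each $E_v$. For each $i$ with $s_i>l_{v(i)}$ let one of them have contact $s_i-l_{v(i)}$ with $\tC_i$, and put the others at general points.

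Since $\chi_h$ is proper, we can choose $Z$ such that $w(l,s)$ exceeds the stated minimum whenever $l_v\geq z_v$ for some $v$. By Proposition \ref{prop:strata}, the components of $\Div_h^Z(s)$ of maximal dimension then correspond to the minimum points $l$, and their dimension is $d_Z-w(l,s)$.
\end{proof}

\subsection{Weights and the motivic Poincar\'e series}
Floer homology retains only the combination $b-2n$ of the two lattice gradings. The variety retains both. Put
$$\rho_{b,n}(s)=\rank H_b(S_n\cap\frX_s,S_n\cap\frX_s^+;\Z).$$
Following \cite{CDG2}, define for $\cL\in\Cl_h$
$$P^m_\cL(\mathbf t;q)=\sum_{s\geq0}\ \sum_{J\subset\{1,\dots,r\}}(-1)^{|J|}\,\frac{q^{\hh_\cL(s+E_J)}}{1-q}\,\mathbf t^s .$$
For $\cL=\cO$ this is the motivic Poincar\'e series of $(C,o)$. We integrate constructible functions against the virtual Poincar\'e polynomial $[\,\cdot\,]$, normalized by $[\C]=q^{-1}$.

\begin{theorem}\label{th:weights}
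Only even weights occur in $H_c^*(\Div^Z_h(s),\Q)$, and
$$\rho_{b,n}(s)=\dim{\rm Gr}^W_{2d_Z-2n}\,H_c^{2d_Z-2n+b}(\Div^Z_h(s),\Q).$$
Consequently
$$\sum_{s,b,n}(-1)^b\rho_{b,n}(s)\,q^n\,\mathbf t^s=\int_{\Cl_h}q^{\,p_g-h^1(\cL)}\,P^m_\cL(\mathbf t;q).$$
\end{theorem}

\begin{proof}
Equivariant cohomology with algebraic supports carries a functorial mixed Hodge structure \cite{De}. Consider first a single cube, as in \ref{ss:cube}. The Mayer--Vietoris spectral sequence of the $T_J$ has the terms $H^{2k}_\T(W,W\setminus T_J)$. They are pure of weight $2k$ and contribute to the total degree $2k-|J|$. In a fixed total degree, the filtration by $|J|\leq b$ is therefore the weight filtration. On the lattice side it is the filtration by homological degree at most $b$, by Lemma \ref{lem:num}(c). As $\kappa$ is algebraic, $\Phi$ maps $\oplus_{n'\leq n}H_*(S_{n'}\cap\square,S_{n'}\cap\square^+)$ onto the part of weight at most $2n+2\beta$.

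Now compute $\bH_*(\frX_s,\frX_s^+)$ by the Mayer--Vietoris double complex of the $\frX_{s+E_J}\cap R$, $J\subset\{1,\dots,r\}$. Filter it by $|l|-|J|$, where $l$ refers to the lowest vertex of a cube, and do the same on the geometric side. The first pages are direct sums of the groups just considered, so $\Phi$ identifies the two spectral sequences. The geometric one consists of mixed Hodge structures, and the lattice one splits according to $n$. The weight filtration and the filtration by $n$ agree on the first page, hence on all pages. Since ${\rm Gr}^W$ is exact, Poincar\'e duality gives the first assertion.

It follows that the coefficient of $\mathbf t^s$ on the left is $q^{d_Z}[\Div^Z_h(s)]$. Stratify $\Cl_h$ so that $h^1(\cL)$ and the numbers $\hh_\cL(s+E_J)$ are constant on each piece. There $\cD(s+E_J)$ is a vector bundle of rank $\chi_h(Z)+h^1(\cL)-\hh_\cL(s+E_J)$. Inclusion--exclusion gives the integral.
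\end{proof}

\subsection{Example. A cusp on $x^2+y^3+z^7=0$}\label{ss:ex}
Here $H=0$ and $p_g=1$. The resolution graph has a central $(-1)$--vertex and three leaves, with self-intersections $-2$, $-3$ and $-7$. Let $C=\{z=0\}$. Its strict transform meets the $(-7)$--curve, and $L$ is the singular fibre of order $7$ in $\Sigma(2,3,7)$. The semigroup of $C$ is $\langle2,3\rangle$. So at $s=1$ the first page of \cite{NF} vanishes, as does the coefficient of the Poincar\'e series.

However, $\Lambda(0,1)$ consists of the single cycle $l=(6;3,2,1)$, and $w(l,1)=0$. The divisors with $(D\cdot C)=1$ are the images of the discs transversal to the $(-7)$--curve, away from the node and from $p_1$. None of them is a Cartier divisor. By Proposition \ref{prop:strata}, they form a copy of $\C^*$ up to affine bundles. Therefore
$$\HFL^-(M,L,0,1)\simeq\F\oplus\F,$$
in degrees $0$ and $-1$, and this group has Euler characteristic zero. By Theorem \ref{th:C}, the support of $\HFL^-$ is all of $\Z_{\geq0}$.

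\end{document}
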